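\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Om}{\Omega}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\At}{\operatorname{At}}
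\newcommand{\dbar}{\bar\partial}

\title{Regular foliations with trivial first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular foliation with trivial first Chern class on a compact K\"ahler manifold is a direct summand of the tangent bundle. For projective manifolds, we deduce the Beauville--Bogomolov decomposition for foliations conjectured by Touzet. We also show that a Poisson structure on a compact K\"ahler manifold has a zero if and only if it pairs trivially with all holomorphic 2-forms. In particular, every Poisson structure on a Fano manifold has a zero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Foliations with trivial first Chern class} \label{intro: foliations}
By the Beauville--Bogomolov theorem \cite{Bea83}, a compact K\"ahler manifold with $c_1 = 0$ has a finite \'etale cover which is the product of a torus and a simply connected manifold. One expects a similar statement when only a regular foliation $F \subset T_X$ has $c_1(F) = 0$. Namely, $F$ should have a holomorphic complement in $T_X$. Moreover, after a finite \'etale cover, $F$ should be the sum of a flat foliation and the tangent bundle of a simply connected Calabi--Yau factor of $X$. This conjecture goes back to Touzet; see \cite{Tou08, PT13, Dru17b, DPPT24}.

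Touzet settled the case of codimension one in \cite{Tou08}. Loray, Pereira and Touzet constructed the complement when $K_X$ is pseudo-effective \cite[Section~5]{LPT18}. For projective $X$, Druel described the foliations of codimension two when $K_X$ is not nef, and those of small rank when $K_X$ is pseudo-effective \cite{Dru17b}. H\"oring and Peternell proved that the leaves are algebraic when $c_2(F) \neq 0$ and all symmetric powers of $F$ are stable \cite{HP19}. The closest work to ours is that of Druel, Pereira, Pym and Touzet \cite{DPPT24}. It treats numerically flat foliations on compact K\"ahler manifolds, and foliations of rank two on projective manifolds.

As far as we know, for a uniruled $X$ and arbitrary rank and codimension, even the existence of a complement was open. The difficulty is that the birational steps of the minimal model program lead out of the class of smooth varieties.

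\subsection{Poisson structures} \label{intro: Poisson}
Carrell and Lieberman showed that a vector field on a compact K\"ahler manifold has a zero exactly when it pairs trivially with all holomorphic 1-forms \cite{CL73}. It is natural to ask for the same statement for Poisson bivectors and 2-forms. Partial results were obtained in \cite{DPPT24}. A global form of the Weinstein splitting theorem was proved in \cite{DPPT22}, assuming that there is a compact leaf with finite fundamental group.

The question is related to Bondal's conjecture \cite{Bon93}, which predicts, among other things, that a Poisson structure on a Fano manifold vanishes along a curve. That conjecture is known in low dimensions, see \cite{Pol97, GP13, DPPT26}. In arbitrary dimension, we do not know an earlier proof that there is even one zero.

\subsection{Main results}

\subsubsection{Existence of a complement}
Let $F$ be a regular foliation with $c_1(F) = 0$ on a compact K\"ahler manifold $X$. We prove that there is a regular foliation $G$ such that
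\[
T_X = F \oplus G,
\]
with no restriction on the rank, the codimension or $K_X$. This is Theorem~\ref{thm: splitting}.

Our starting point is an idea from Dumanski's work on perverse coherent sheaves \cite{Dum25}: a Lie algebroid can replace a missing group action. Its orbits are smooth, coherent modules are locally free along them, and one can argue by induction over invariant subvarieties. The algebroids we meet may have infinitely many orbits, so we use a \emph{minimal} invariant subvariety $Y$ in place of a closed orbit. It is smooth, and all coherent modules on it are locally free.

This removes the difficulty mentioned above. We show that rational curves of least degree among the $K_Y$-negative ones sweep out an invariant subvariety, and hence cover $Y$. The fibration they generate corresponds to a submodule of the normal bundle of $F$, and hence is smooth. So we can argue by induction on the dimension, and no birational step occurs. Finally, the existence of a complement is detected by a cohomology class, so it passes from $Y$ to $X$.

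Several ingredients are borrowed. The Hodge-theoretic criterion for a complement and the non-uniruled case come from \cite{Dem02, LPT18}. Deformations of curves along a foliation are due to Miyaoka \cite{Miy87}. Bott's vanishing theorem \cite{Bot70} was applied to regular foliations on Fano manifolds in \cite{Dru17a}. For non-projective $X$ we use Ou's characterization of uniruledness \cite{Ou25}.

\subsubsection{The decomposition}
For projective $X$, we prove the whole conjecture of Section~\ref{intro: foliations}, see Theorem~\ref{thm: decomposition}. We use the complement to show that $F$ is polystable. A symmetry of the Atiyah class then forces the holonomy of a non-flat summand to be special linear or symplectic, which is the situation treated in \cite{HP19}.

\subsubsection{Poisson manifolds}
Let $\pi$ be a Poisson structure of minimal rank $2r$ on a compact K\"ahler manifold. We prove that it splits globally into a symplectic foliation of rank $2r$ and a transverse Poisson structure which has a zero (Theorem~\ref{thm: Poisson}). The Poisson analog of the Carrell--Lieberman theorem follows (Corollary~\ref{cor: zeros}).

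\subsection{Directions for further research}

\subsubsection{The K\"ahler decomposition}
We prove Theorem~\ref{thm: decomposition} only for projective manifolds, since we use the algebraicity theorems of \cite{CP19, HP19}. It would be interesting to remove this assumption.

\subsubsection{Bondal's conjecture}
We produce a zero of a Poisson structure on a Fano manifold, but not a curve of zeros. For the latter, one would need a version of Proposition~\ref{prop: fibration} which allows isolated singular points.

\subsection{The paper is organized as follows}
Section~\ref{sec: algebroids} contains the preliminaries on invariant subvarieties and a criterion for the existence of a complement. The complement is constructed in Section~\ref{sec: splitting}. The decomposition theorem is proved in Section~\ref{sec: decomposition}. Section~\ref{sec: Poisson} is devoted to Poisson manifolds.

\section{Lie algebroids and foliations} \label{sec: algebroids}

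In this section, we fix notation and prove the general lemmata used later.

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n$, with K\"ahler form $\kappa$. A subvariety is a reduced closed analytic subset. A \textbf{foliation} is an involutive holomorphic subbundle $F \subset T_X$, so it is regular unless we call it singular. We write $N = T_X/F$ and $K_F = \det F^*$. Chern classes have real coefficients. Recall that a line bundle with $c_1 = 0$ has a flat Hermitian metric, and that holomorphic forms with values in such a bundle are closed.

\subsection{Minimal invariant subvarieties}
Let $\cL$ be a holomorphic Lie algebroid on $X$ with anchor map $\rho$. We need two examples: a foliation, and the cotangent bundle of a Poisson manifold.

\begin{definition}
A subvariety is \textbf{invariant} if it is preserved by the local flows of the vector fields $\rho(\ell)$, for local sections $\ell$ of $\cL$. A nonempty invariant subvariety is \textbf{minimal} if it contains no other nonempty invariant subvariety.
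\end{definition}

For a foliation, a subvariety is invariant if and only if it is a union of leaves. The next lemma is our substitute for \cite[Lemmas~2.3 and~2.7]{Dum25}, which concern a single orbit.

\begin{lem} \label{lem: minimal}
\begin{enumerate}[a)]
\item Every nonempty invariant subvariety contains a minimal one.
\item A minimal invariant subvariety is smooth and connected.
\item If $X$ itself is minimal, then every $\cO_X$-coherent $\cL$-module is locally free.
\end{enumerate}
\end{lem}

\begin{proof}
Descending chains of subvarieties of a compact manifold stabilize, which gives a). Local flows preserve the irreducible components and the singular locus of an invariant subvariety, which gives b).

Let $M$ be a coherent module, and let $\ell$ be a local section of $\cL$. Over $\bC[\epsilon]/\epsilon^2$, the operator $1 + \epsilon \ell$ identifies $M[\epsilon]$ with its pullback under the automorphism $1 + \epsilon\rho(\ell)$. Fitting ideals commute with base change, so those of $M$ are stable under $\rho(\ell)$. Hence the locus where $M$ is not locally free is a proper invariant subvariety, and it is empty.
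\end{proof}

\subsection{The Bott connection}
For a foliation $F$, the Lie bracket makes $N$ an $F$-module. If $F_+ \supset F$ is a saturated involutive subsheaf of $T_X$, then $F_+/F$ is a submodule of $N$. We use Bott's vanishing theorem \cite{Bot70} in the following form.

\begin{lem} \label{lem: Bott}
Let $\Sigma \subset X$ be a subvariety. Suppose that $c_1(N)^{\dim S} \cdot S \neq 0$ for every irreducible subvariety $S \subset \Sigma$ of positive dimension. Then $\Sigma$ contains no germ of an analytic curve tangent to $F$.
\end{lem}

\begin{proof}
In foliated charts, the transition functions of $\det N$ are constant along the leaves. So $c_1(N)$ lies in the image of $H^1(X, N^*) \to H^1(X, \Om^1_X)$.

Suppose $C \subset \Sigma$ is an irreducible germ tangent to $F$. Let $S$ be the smallest subvariety containing $C$. It is irreducible, of some dimension $s > 0$. The support of the cokernel of $N^*|_S \to \Om^1_S$ contains $C$, so it equals $S$. Therefore, on a resolution $\widetilde S$, the map from the pullback of $\Lambda^s N^*$ to $\Om^s_{\widetilde S}$ is zero. Since $c_1(N)^s$ comes from $H^s(X, \Lambda^s N^*)$, we get $c_1(N)^s \cdot S = 0$, a contradiction.
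\end{proof}

\subsection{A criterion for the existence of a complement}
The map $w \mapsto \iota_w \kappa$ extends to a homomorphism of exterior algebras $v \mapsto v^\flat$, from $p$-vectors to $(0,p)$-forms. Up to a nonzero constant, $v^\flat$ is the contraction of $v$ with $\kappa^p$. Let $L$ be a flat Hermitian line bundle. For $v \in H^0(X, \Lambda^p T_X \otimes L)$, the form $v^\flat$ is thus $\dbar$-closed, and it defines a class $[v^\flat] \in H^p(X, L)$.

The following argument is well known, compare \cite[Section~5]{LPT18}.

\begin{lem} \label{lem: Hodge}
One has $[v^\flat] \neq 0$ if and only if $\xi(v) \neq 0$ for some $\xi \in H^0(X, \Om^p_X \otimes L^{-1})$. In this case, one can take for $\xi$ the conjugate of the harmonic representative of $[v^\flat]$.
\end{lem}

\begin{proof}
For any such $\xi$, the holomorphic function $\xi(v)$ is constant. In an orthonormal frame one checks that
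\[
\xi \wedge v^\flat \wedge \kappa^{n-p} = c\, \xi(v)\, \kappa^n,
\]
where $c \neq 0$ depends only on $n$ and $p$. Since $\xi$ is closed, the integral of the left-hand side depends only on $[v^\flat]$. So $\xi(v) \neq 0$ implies $[v^\flat] \neq 0$.

Conversely, the harmonic representative of $[v^\flat]$ is $\bar\xi$ for a holomorphic $\xi$. If it is nonzero, then $\int \xi \wedge \bar\xi \wedge \kappa^{n-p} \neq 0$, and hence $\xi(v) \neq 0$.
\end{proof}

Let $E \subset T_X$ be a saturated subsheaf of rank $p$ with $c_1(E) = 0$. The inclusion defines a section $v_E$ of $\Lambda^p T_X \otimes (\det E)^{-1}$.

\begin{prop} \label{prop: criterion}
One has $[v_E^\flat] \neq 0$ if and only if $E$ is a subbundle with a holomorphic complement in $T_X$. Every such complement is involutive.
\end{prop}

\begin{proof}
Suppose $T_X = E \oplus G$. The projection to $E$ induces a form $\xi \colon \Lambda^p T_X \to \det E$ with $\xi(v_E) = 1$, so $[v_E^\flat] \neq 0$. This form is closed and its kernel is $G$, so $G$ is involutive.

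Conversely, suppose $[v_E^\flat] \neq 0$, and choose $\xi$ with $\xi(v_E) = 1$. Then $v_E$ is decomposable and vanishes nowhere, so $E$ is a subbundle. The map
\[
T_X \to \Lambda^{p-1} E^* \otimes \det E \simeq E, \qquad w \mapsto (\iota_w \xi)|_E
\]
is an isomorphism on $E$. Its kernel is a complement.
\end{proof}

\begin{cor} \label{cor: restriction}
Let $F$ be a foliation with $c_1(F) = 0$, and let $Y \subset X$ be a connected invariant submanifold. If $F|_Y$ has a holomorphic complement in $T_Y$, then $F$ has one in $T_X$.
\end{cor}

\begin{proof}
Along $Y$, the polyvector $v_F$ is tangent to $Y$. So $[v_F^\flat]$ restricts to the corresponding class of $F|_Y$, which is nonzero.
\end{proof}

\section{Splitting of the tangent bundle} \label{sec: splitting}

In this section, $F$ is a foliation of rank $p > 0$ with $c_1(F) = 0$. In particular, $c_1(N) = c_1(X)$.

\subsection{The non-uniruled case}
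This case is due to \cite{LPT18}. We recall the argument.

\begin{lem} \label{lem: non-uniruled}
If $X$ is not uniruled, then $F$ has a holomorphic complement.
\end{lem}

\begin{proof}
The bundle $K_X$ is pseudo-effective, by \cite{BDPP13} for projective $X$ and by \cite{Ou25} in general. Hence $\det N^*$ has a singular metric $e^{-\psi}$ with semipositive curvature. Put $q = n - p$, and let $\eta \in H^0(X, \Om^q_X \otimes \det N)$ be the form defining $F$. Demailly proved that in this situation $\eta$ is parallel for the dual metric \cite{Dem02}. So the nonzero positive current $\Theta = i^{q^2} e^{\psi}\, \eta \wedge \bar\eta$ is closed.

Up to a constant, $v_F^\flat$ is the image of $\kappa^p$ under $\Om^p_X \to K_F$. If $[v_F^\flat] = 0$, there is a smooth $(p,p-1)$-form $u$ such that $\kappa^p - \dbar u$ lies in the ideal generated by $N^*$. This ideal is killed by $\eta$. Therefore $\int \Theta \wedge \kappa^p = \int \Theta \wedge \dbar u = 0$, which is absurd. Now apply Proposition~\ref{prop: criterion}.
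\end{proof}

\subsection{A family of rational curves}
Assume now that $X$ is uniruled. Then it contains a rational curve $C$ with $c_1(X) \cdot C > 0$. Curves of bounded $\kappa$-degree have only finitely many homology classes, so we can choose such a curve of least $\kappa$-degree. Let $\beta$ be its class. We call rational curves of this class \textbf{$\beta$-curves}.

Suppose a sum of rational curves has class $\beta$. One of them has positive intersection with $c_1(X)$, so its degree is at least $\kappa \cdot \beta$, and it is the whole sum. Thus $\beta$-curves cannot degenerate to reducible or multiple curves. It follows that the space $\cM$ of morphisms $\bP^1 \to X$ of class $\beta$, taken modulo $\operatorname{Aut}\bP^1$, is compact. It carries a universal $\bP^1$-bundle $\cU \to \cM$, with a map $\ev \colon \cU \to X$. The spaces $\cM$ and $\cU$ lie in Fujiki's class $\cC$ \cite{Fuj82}. So every irreducible subvariety of a product of copies of $\cU$ is dominated by a compact K\"ahler manifold.

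Let $\cR_k \subset X \times X$ be the set of pairs of points joined by a chain of $k$ $\beta$-curves, with repetitions allowed. It is the image of the compact space of chains
\[
\cC_k = (\cU \times_\cM \cU) \times_X \dots \times_X (\cU \times_\cM \cU)
\]
under the two endpoint maps $e_0, e_k \colon \cC_k \to X$. Hence it is a subvariety. Put $\Sigma_k(x) = \{y \mid (x,y) \in \cR_k\}$, and let $t = (c_1(X) \cdot \beta)/(\kappa \cdot \beta) > 0$.

\begin{lem} \label{lem: chains}
Let $S \subset \Sigma_k(x)$ be an irreducible subvariety, and let $\widetilde S$ be a K\"ahler resolution of $S$. Then $c_1(X)$ and $t[\kappa]$ have the same pullback to $H^2(\widetilde S, \bR)$. Consequently, $\Sigma_k(x)$ contains no germ of a curve tangent to $F$.
\end{lem}

\begin{proof}
Put $\zeta = c_1(X) - t[\kappa]$. The class $\ev^*\zeta$ vanishes on the fibers of $\cU \to \cM$, so by the Leray--Hirsch theorem it comes from $\cM$. Hence the two pullbacks of $\zeta$ to $\cU \times_\cM \cU$ agree, and $e_k^*\zeta = e_0^*\zeta$ on $\cC_k$. In particular, $e_k^*\zeta$ vanishes on $e_0^{-1}(x)$.

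Some irreducible subvariety of $e_0^{-1}(x)$ maps onto $S$. Choose a compact K\"ahler manifold which dominates both this subvariety and $\widetilde S$, compatibly with the maps to $S$. The pullback of $\zeta$ to it is zero. A surjective map of compact K\"ahler manifolds is injective on real cohomology, so $\zeta$ vanishes on $\widetilde S$.

For $s = \dim S$ we get $c_1(N)^s \cdot S = t^s \kappa^s \cdot S > 0$. The last claim follows from Lemma~\ref{lem: Bott}.
\end{proof}

\subsection{Moving the curves along the leaves}

\begin{lem} \label{lem: sweep}
The subvariety $\ev(\cU)$ swept out by the $\beta$-curves is invariant.
\end{lem}

\begin{proof}
Let $f \colon \bP^1 \to X$ have class $\beta$, and put $x = f(0)$. It suffices to show that $\ev(\cU)$ contains a neighborhood of $x$ in its leaf. Indeed, $\ev(\cU)$ then meets each leaf in an open and closed subset.

We deform $f$ along $F$, as in \cite{Miy87}. Near a point $(s_0, f(s_0))$ of the graph of $f$, choose a local submersion $h$ defining $F$, and consider
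\[
\cY = \{(s,y) \in \bP^1 \times X \mid h(y) = h(f(s))\}.
\]
The germ of this set does not depend on $h$. So we obtain a manifold $\cY$ of dimension $p+1$, defined near the graph. It fibers over $\bP^1$, and its fibers are plaques of $F$. The graph is a section with normal bundle $f^*F$. Hence the space of sections of $\cY$ has dimension at least
\[
h^0(f^*F) - h^1(f^*F) = \deg f^*F + p = p
\]
at this point. Let $D$ be an irreducible germ of that space of dimension at least $p$. It parametrizes maps $f_d \colon \bP^1 \to X$ of class $\beta$, such that $f_d(s)$ lies in the plaque through $f(s)$ for all $s$.

Consider the map $d \mapsto f_d(0)$ from $D$ to the plaque through $x$. Suppose that its fiber over $x$ contains a germ of a curve $\Delta$. For $d \in \Delta$, the curve $f_d(\bP^1)$ passes through $x$, so it lies in $\Sigma_1(x)$. For some $s$, the map $d \mapsto f_d(s)$ is not constant on $\Delta$. Its image is a germ of a curve in $\Sigma_1(x)$ tangent to $F$, contrary to Lemma~\ref{lem: chains}.

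So the map from $D$ to the plaque is finite at $f$. The plaque is smooth of dimension $p \leq \dim D$, hence the image contains a neighborhood of $x$ in it.
\end{proof}

\subsection{The quotient}

\begin{prop} \label{prop: fibration}
Suppose that $X$ is uniruled and has no nonempty proper invariant subvarieties. Then there are a submersion $\varphi \colon X \to B$ onto a compact K\"ahler manifold of smaller dimension, and a foliation $F_B$ on $B$, such that $d\varphi$ induces an isomorphism $F \simeq \varphi^* F_B$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem: sweep}, the $\beta$-curves cover $X$. Choose a covering irreducible component of $\cM$. By Campana's theorem \cite{Cam81}, it has an almost holomorphic quotient. That is, there is a meromorphic map on $X$ which restricts, on a dense Zariski open subset, to a proper submersion $\varphi^\circ \colon X^\circ \to B^\circ$ with connected fibers. Its very general fiber is an equivalence class for the relation generated by the chosen curves. In particular, the fibers have positive dimension.

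The manifold $X^\circ \times_{B^\circ} X^\circ$ is connected, and its very general point lies in some $\cR_k$. By Baire's theorem, it is contained in $\cR_k$ for one $k$, which we fix.

Let $\cP \subset T_X$ be the saturated subsheaf extending $T_{X^\circ/B^\circ}$. It is a possibly singular foliation. It is a subbundle on an open set $X'$ whose complement has codimension at least 2. Two points on a plaque of $\cP$ in $X'$ are a limit of pairs of points on fibers of $\varphi^\circ$. Since $\cR_k$ is closed, the plaque through $x \in X'$ lies in $\Sigma_k(x)$. By Lemma~\ref{lem: chains}, it contains no germ of a curve tangent to $F$. A nonzero distribution has integral curves, so we conclude:
\begin{equation} \label{eq: transverse}
F_y \cap \cP_y = 0 \quad \text{for a general point $y$ of every plaque of $\cP$ in $X'$.}
\end{equation}

\emph{Step 1: the foliation descends to $B^\circ$.} Let $\Phi$ be a fiber of $\varphi^\circ$ over a point $b$. By \eqref{eq: transverse}, the map $F|_\Phi \to T_b B^\circ \otimes \cO_\Phi$ is generically injective. Its $p$-th exterior power is given by sections of $K_F|_\Phi$, not all zero. This line bundle has $c_1 = 0$, so its nonzero sections vanish nowhere and are proportional. Therefore the map is injective at every point of $\Phi$, and its image is a constant subspace of $T_b B^\circ$.

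These subspaces form a subbundle $F_B^\circ \subset T_{B^\circ}$. Its local sections lift uniquely to sections of $F$. As $F$ is involutive, so is $F_B^\circ$, and hence so is its preimage $F \oplus \cP$ on $X^\circ$.

\emph{Step 2: the sheaf $\cP$ is a subbundle.} Let $F_+$ be the saturation of $F + \cP$ in $T_X$. It is involutive, so $N_1 = F_+/F$ is an $F$-submodule of $N$. By Lemma~\ref{lem: minimal}, $N/N_1$ is locally free. Thus $N_1$ is a subbundle of $N$.

We claim that $\cP \to N_1$ is an isomorphism. Both sheaves are reflexive of the same rank, so it is enough to check this in codimension one. Suppose that $F_y \cap \cP_y \neq 0$ for all $y \in D \cap X'$, where $D$ is an irreducible divisor. By Step~1, $D$ does not meet $X^\circ$. Then $D$ is tangent to $\cP$. Otherwise the plaques meeting $D$ would fill an open set, and one of them would lie in a fiber of $\varphi^\circ$. So $D$ contains a plaque of $\cP$, which contradicts \eqref{eq: transverse}.

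Hence $\cP$ is a subbundle of $T_X$, and $F_+ = F \oplus \cP$ everywhere.

\emph{Step 3: the quotient is smooth.} The fiber $\Phi$ has trivial normal bundle, so $c_1(\Phi) = t[\kappa|_\Phi]$ by Lemma~\ref{lem: chains}. Thus $\Phi$ is a Fano manifold, and it is rationally connected. A regular foliation on a compact K\"ahler manifold with a compact rationally connected leaf is the relative tangent bundle of a submersion onto a compact K\"ahler manifold \cite[Corollary~2.11]{Hor07}. So $\cP = T_{X/B}$ for such a submersion $\varphi \colon X \to B$.

The foliation $F_+$ contains $T_{X/B}$, so it is the preimage of a foliation $F_B$. Finally, $\varphi^* F_B \simeq F_+/\cP \simeq F$.
\end{proof}

\subsection{Main result}

\begin{thm} \label{thm: splitting}
Let $F$ be a regular foliation with $c_1(F) = 0$ on a compact K\"ahler manifold $X$. Then there is a regular foliation $G$ such that $T_X = F \oplus G$.
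\end{thm}

\begin{proof}
By Proposition~\ref{prop: criterion}, it is enough to find a holomorphic complement. We use induction on $\dim X$. By Lemma~\ref{lem: minimal} and Corollary~\ref{cor: restriction}, we may replace $X$ by a minimal invariant subvariety.

If $X$ is not uniruled, apply Lemma~\ref{lem: non-uniruled}. Otherwise take $\varphi \colon X \to B$ from Proposition~\ref{prop: fibration}. We have $c_1(F_B) = 0$, because $\varphi^*$ is injective on real cohomology. By induction, $F_B$ has a complement $G_B$. Then $(d\varphi)^{-1}(\varphi^* G_B)$ is a complement to $F$.
\end{proof}

\begin{cor}
A rationally connected projective manifold has no nonzero regular foliation with $c_1 = 0$.
\end{cor}

\begin{proof}
On such a manifold, a line bundle with $c_1 = 0$ is trivial, and there are no nonzero holomorphic forms of positive degree. A complement to $F$ would give a nonzero $p$-form.
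\end{proof}

\section{Decomposition of projective manifolds} \label{sec: decomposition}

In this section, $X$ is projective and $\kappa$ represents an ample class. Stability means slope stability with respect to $\kappa$. We fix a foliation $F$ of rank $p$ with $c_1(F) = 0$, together with a complement $G$.

\subsection{Polystability}

\begin{lem} \label{lem: polystable}
Let $E \subset F$ be a nonzero saturated subsheaf. Then $c_1(E) \cdot \kappa^{n-1} \leq 0$. If equality holds, then $c_1(E) = 0$, and $E$ is a foliation and a direct summand of $F$. In particular, $F$ is polystable.
\end{lem}

\begin{proof}
Suppose $E$ has positive degree on some movable curve class. By Campana--P\u{a}un \cite{CP19}, $X$ is then covered by rational curves tangent to $F$. A general one, $f \colon \bP^1 \to X$, is free. The bundle $f^*F$ has degree zero and is a summand of the globally generated bundle $f^*T_X$, so it is trivial. But it receives the nonzero map $df$ from $\cO(2)$, a contradiction.

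So $(\det E)^{-1}$ is pseudo-effective by \cite{BDPP13}. This gives the inequality, and shows that equality forces $c_1(E) = 0$.

Assume $c_1(E) = 0$, and let $e$ be the rank of $E$. Let $\xi \colon \Lambda^p T_X \to \det F$ be the form given by the projection along $G$. The contraction $\gamma = \iota_{v_E} \xi$ is a nonzero holomorphic $(p-e)$-form with values in a flat Hermitian line bundle. By the hard Lefschetz theorem, the Dolbeault class of $\gamma \wedge \kappa^{n-p+e}$ is nonzero.

Write $\kappa = \kappa_F + \kappa_G$, using the decomposition $\Om^1_X = F^* \oplus G^*$ in the holomorphic index. Both terms are $\dbar$-closed. The form $\gamma$ takes values in $\Lambda^{p-e} F^*$. Hence, for nonzero constants $c$ and $c'$,
\[
\gamma \wedge \kappa^{n-p+e} = c\, \gamma \wedge \kappa_F^{e} \wedge \kappa_G^{n-p} = c'\, \xi \wedge v_E^\flat \wedge \kappa_G^{n-p}.
\]
It follows that $[v_E^\flat] \neq 0$. By Proposition~\ref{prop: criterion}, $E$ is a summand of $T_X$, and so $F = E \oplus E'$ for some $E'$.

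We have $c_1(E') = 0$, so the complement $E \oplus G$ of $E'$ is involutive by the same proposition. Therefore $E = F \cap (E \oplus G)$ is involutive.
\end{proof}

\subsection{Holonomy}
By Lemma~\ref{lem: polystable} and \cite{UY86}, $F$ has a Hermite--Einstein metric. We use the following standard facts, see \cite{Kob87}. Parallel subbundles of tensor bundles of $F$ are holomorphic direct summands with $c_1 = 0$. Such a subbundle is stable if and only if its holonomy representation is irreducible. It is flat if and only if $c_2 \cdot \kappa^{n-2} = 0$.

The Zariski closure $H$ of the holonomy group is reductive, and $\pi_1(X)$ surjects onto its finite group of components. After a finite \'etale cover, we may and do assume that $H$ is connected.

\begin{lem} \label{lem: holonomy}
Let $E \subset F$ be an irreducible parallel subbundle which is not flat. Then all symmetric powers $S^l E$ are stable.
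\end{lem}

\begin{proof}
Let $V$ be a fiber of $E$. The image of $\operatorname{Lie} H$ in $\mathfrak{gl}(V)$ is reductive and irreducible, so its center consists of scalars. Hence its intersection $\fh$ with $\mathfrak{sl}(V)$ is also irreducible. Denote the corresponding parallel subbundle by $\fh_E \subset \End E$.

We compute the Atiyah class $\At(E) \in H^1(X, \Om^1_X \otimes \End E)$ in two ways. First, it is represented by the curvature. The trace of the curvature is harmonic and represents a multiple of $c_1(E) = 0$, so it vanishes. Thus $\At(E)$ comes from $H^1(X, \Om^1_X \otimes \fh_E)$.

Second, by Lemma~\ref{lem: polystable} and Proposition~\ref{prop: criterion}, we have $T_X = E \oplus G_E$ with both summands involutive. So $X$ has an atlas with coordinates $(x,y)$ in which $E$ is spanned by the $\partial/\partial x_i$, and the transition maps have the form $x' = x'(x)$, $y' = y'(y)$. On each chart, take the connection on $E$ for which the $\partial/\partial x_i$ are parallel. On an overlap, two such connections differ by
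\[
\pm \sum_{i,j,k} \frac{\partial^2 x'_k}{\partial x_i \partial x_j}\, dx_i \otimes dx_j \otimes \frac{\partial}{\partial x'_k}.
\]
So $\At(E)$ comes from $H^1(X, S^2 E^* \otimes E)$.

Altogether, $\At(E)$ lies in $H^1(X, E^* \otimes E^* \otimes E)$, and it comes from each of the parallel subbundles $A = E^* \otimes \fh_E$ and $A' = S^2 E^* \otimes E$. If $A \cap A' = 0$, then $A \oplus A'$ is a direct summand, and $\At(E) = 0$. In that case $c_2(E) = 0$ and $E$ is flat, contrary to our assumption. Hence the first prolongation
\[
\fh^{(1)} = (V^* \otimes \fh) \cap (S^2 V^* \otimes V)
\]
is nonzero.

By the theorem of Cartan and Kobayashi--Nagano \cite{KN65}, an irreducible complex subalgebra of $\mathfrak{gl}(V)$ with nonzero first prolongation is $\mathfrak{sl}(V)$, or is $\mathfrak{sp}(V)$, or contains the scalars. So $\fh$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. In both cases, every $S^l V$ is irreducible.
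\end{proof}

\subsection{Main result}
We need two more results from the literature. In both, $E$ is a regular foliation with $c_1(E) = 0$ on a projective manifold $X$.
\begin{enumerate}[(A)]
\item If all $S^l E$ are stable and $c_2(E) \cdot \kappa^{n-2} \neq 0$, then the leaves of $E$ are algebraic. This is the theorem of H\"oring--Peternell \cite{HP19}, which builds on \cite{Dru18}.
\item If the leaves of $E$ are algebraic, then there is a finite \'etale cover $Y \times Z \to X$, with $Y$ and $Z$ projective manifolds, on which $E$ becomes $T_Z$. See \cite[Section~5]{LPT18} and \cite[Theorem~1.5]{Dru21}.
\end{enumerate}

\begin{thm} \label{thm: decomposition}
Let $F$ be a regular foliation with $c_1(F) = 0$ on a projective manifold $X$. Then there is a finite \'etale cover $Y \times Z \to X$ on which $F$ becomes $F_Y \oplus T_Z$. Here $Z$ is simply connected with trivial canonical bundle, and $F_Y$ is a regular foliation on $Y$ which admits a flat Hermitian metric.
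\end{thm}

\begin{proof}
We use induction on the rank. Pass to a cover on which $H$ is connected, and write $F$ as a sum of irreducible parallel subbundles. If all of them are flat, take $Z$ to be a point.

Otherwise let $E$ be a non-flat summand. It is a foliation with $c_1(E) = 0$ by Lemma~\ref{lem: polystable}. By Lemma~\ref{lem: holonomy} and (A), its leaves are algebraic. By (B), after a further cover we have $X = Y_1 \times Z_1$ and $E = T_{Z_1}$.

Since $F$ is involutive and contains $T_{Z_1}$, it equals $F_1 \oplus T_{Z_1}$ for a foliation $F_1$ on $Y_1$. Both $c_1(F_1)$ and $c_1(Z_1)$ vanish. Apply the induction hypothesis to $F_1$ and the Beauville--Bogomolov theorem to $Z_1$, and move the abelian factor of $Z_1$ into $Y$.
\end{proof}

\section{Poisson manifolds} \label{sec: Poisson}

In this section, we apply the above to the Lie algebroid $\Om^1_X$ of a holomorphic Poisson structure $\pi$. We do not assume that $\pi$ has constant rank.

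\subsection{Splitting off the minimal rank}

\begin{thm} \label{thm: Poisson}
Let $(X, \pi)$ be a compact K\"ahler Poisson manifold, and let $2r$ be the minimal rank of $\pi$. Then there are regular foliations $F$ and $G$ with
\[
T_X = F \oplus G, \qquad \pi = \pi_F + \pi_G, \qquad \pi_F \in H^0(\Lambda^2 F), \quad \pi_G \in H^0(\Lambda^2 G),
\]
such that $F$ has rank $2r$ and $\pi_F$ is nondegenerate on it. The bivectors $\pi_F$ and $\pi_G$ are commuting Poisson structures, and $\pi_G$ has a zero.
\end{thm}

\begin{proof}
We may assume $r > 0$. The locus where $\pi$ has rank $2r$ is closed and invariant. By Lemma~\ref{lem: minimal}, it contains a compact Poisson submanifold $Y$. The symplectic leaves of $Y$ form a regular foliation, whose determinant is trivialized by $\pi^r$. By Theorem~\ref{thm: splitting} and Proposition~\ref{prop: criterion}, the class $[(\pi^r)^\flat]$ is nonzero on $Y$. Hence it is nonzero on $X$.

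Let $\bar\sigma$ be the harmonic representative of $[\pi^\flat]$, so that $\sigma$ is a holomorphic 2-form. Then $\bar\sigma^r$ is the harmonic representative of $[(\pi^r)^\flat]$, and $\sigma^r(\pi^r) \neq 0$ by Lemma~\ref{lem: Hodge}. For $j > r$, the constant $\sigma^j(\pi^j)$ vanishes on $Y$, so it is zero.

We conclude by the method of subcalibrations from \cite{DPPT22}. View $\sigma$ and $\pi$ as maps $T_X \to \Om^1_X \to T_X$, and let $\theta$ be their composition. The Pfaffian identity gives
\[
\det(1 + z\theta) = \Big( \sum_j c_j\, \sigma^j(\pi^j)\, z^j \Big)^2
\]
with nonzero constants $c_j$. So at every point $\theta$ has exactly $2r$ nonzero eigenvalues, counted with multiplicity. Hence $F = \operatorname{im} \theta^n$ and $G = \ker \theta^n$ are complementary subbundles, and $F$ has rank $2r$. Since $\theta \circ \pi = \pi \circ \theta^*$, we have $\pi = \pi_F + \pi_G$. The bivector $\pi_F$ is nondegenerate because $\theta$ is invertible on $F$. Thus $\pi_G$ vanishes along $Y$.

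Let $\tau$ be the 2-form inverse to $\pi_F$ on $F$, with kernel $G$. It is holomorphic, hence closed, so $G$ is involutive. The gauge transform of $\pi$ by the closed form $z\tau$ is Poisson \cite{SW01}, and it equals $(1+z)^{-1}\pi_F + \pi_G$. As this holds for all $z \neq -1$, we get
\[
[\pi_F, \pi_F] = [\pi_F, \pi_G] = [\pi_G, \pi_G] = 0.
\]
In particular, $F = \operatorname{im} \pi_F$ is involutive.
\end{proof}

\subsection{Consequences}

\begin{cor} \label{cor: zeros}
A Poisson structure $\pi$ on a compact K\"ahler manifold $X$ has a zero if and only if $\sigma(\pi) = 0$ for every holomorphic 2-form $\sigma$. In particular, it has a zero if $h^{2,0}(X) = 0$, for instance if $X$ is Fano or rationally connected.
\end{cor}

\begin{proof}
The function $\sigma(\pi)$ is constant, so it vanishes if $\pi$ has a zero. If $\pi$ has no zero, then $r > 0$, and the form $\tau$ above has $\tau(\pi) \neq 0$.
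\end{proof}

\begin{cor} \label{cor: simply connected}
Every simply connected projective Poisson manifold is the product of a holomorphic symplectic manifold and a Poisson manifold whose bivector has a zero.
\end{cor}

\begin{proof}
The foliation $F$ of Theorem~\ref{thm: Poisson} has trivial determinant. By Theorem~\ref{thm: decomposition}, $X = Y \times Z$ and $F = F_Y \oplus T_Z$. The flat bundle $F_Y$ is trivial, and it is a summand of $T_Y$ by Theorem~\ref{thm: splitting}. Since $Y$ has no nonzero holomorphic 1-forms, $F_Y = 0$.

We have $H^0(Z, T_Z) = 0$, so the K\"unneth formula gives $\pi = \pi_Y + \pi_Z$. The bivector $\pi_Z$ is nondegenerate, because $T_Z = F$ lies in the image of $\pi$. The minimal rank of $\pi$ equals $\dim Z$, so $\pi_Y$ has a zero.
\end{proof}

\begin{example}
The flat part cannot be split off in general. Let $\bC^2/\Lambda$ be an abelian surface, and let $\chi \colon \Lambda \to \bC^\times$ be a character whose associated line bundle is not torsion. Put $X = (\bC^2 \times \bP^1)/\Lambda$, where $\Lambda$ acts on $\bP^1$ through $\chi$. The bivector $\partial_{x_1} \wedge \partial_{x_2}$ descends to a Poisson structure of constant rank 2 on the projective manifold $X$. Its symplectic foliation is flat, and the ruling is a complement. The general leaf is not compact, so this foliation is not the tangent bundle of a factor of any finite cover.
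\end{example}

\end{document}
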